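\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theo}[propo]{Theorem}
\newtheorem{prob}[propo]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[propo]{Definition}
\newtheorem{remk}[propo]{Remark}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}

\title[Spectra in irreducible representations]{Spectra of semisimple elements in
irreducible representations of simple algebraic groups: a comparison with
characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
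\subjclass[2020]{20G05, 20C20, 20C30, 60J65}
\maketitle

{\it Abstract} Let $G$ be a simple algebraic group in characteristic $p>0$. We prove
that the character of an irreducible $G$-module, divided by the Weyl character of the
same highest weight, is non-decreasing on the real Weyl chamber in every dominant
direction. There is no restriction on $p$, on the root system or on the highest
weight. It follows that the spectrum of a one-parameter torus is always at least as
dispersed as in characteristic zero, and that Dynkin's index formula and Frobenius's
formula for the character of a transposition hold in characteristic $p$ as
inequalities. As an application, we determine asymptotically the eigenvalue
multiplicities of all semisimple elements of $\GL_n$ in almost all $p$-restricted
irreducible polynomial representations of degree $O(n)$.

\medskip
Keywords: simple algebraic groups, modular characters, weight multiplicities,
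eigenvalue multiplicities, Brownian motion

\section{Introduction}

The eigenvalue multiplicities of a semisimple element in a representation of a simple
algebraic group $G$ are sums of weight multiplicities. In characteristic zero they are
therefore governed by Weyl's character formula. In characteristic $p>0$ the irreducible
module $L(\lam)$ is only the socle of the induced module $H^0(\lam)$ to which that
formula applies, and it can be a very small part of it. Much of the work on spectra
has accordingly dealt with extreme situations. Testerman and Zalesski \cite{TZ1}
determine the irreducible modules on which a non-regular non-central semisimple element
can have at most one multiple eigenvalue. Regular elements are treated in
\cite{TZ2,Za}, and eigenspaces of small codimension in \cite{Re}. For a general highest
weight one is led to the following question.

\begin{prob}\label{prob}
What does Weyl's formula say about the distribution of the weights of $L(\lam)$, and of
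the eigenvalues of semisimple elements on $L(\lam)$, when $p$ and $\lam$ are arbitrary?
\end{prob}

Weyl's formula bounds each multiplicity from above. This says little about proportions,
as one does not know $\dim L(\lam)$. Premet's theorem \cite{Pr} gives the set of weights
for $p$-restricted $\lam$ (apart from some cases with $p\leq 3$), but not their
multiplicities. Lusztig's character formula holds when $p$ is large relative to the root
system \cite{AJS}, but it fails for some primes exponentially large in the rank
\cite{Wi}. The formulas valid for smaller primes \cite{RW,So} involve the $p$-canonical
basis or the characters of tilting modules, which are themselves hard to estimate.

Our main result is an inequality which holds in all cases. For a $G$-module $M$ and a
vector $\xi$ in the Euclidean space spanned by the weights, put
$$\ch M(\xi)=\sum_\mu \dim M_\mu\, e^{(\mu,\xi)},\qquad \chi_\lam=\ch H^0(\lam).$$
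Let $C$ be the closed dominant Weyl chamber. The induced modules consist of functions on
$G$, so a submodule $M\subseteq H^0(\lam)$ can be multiplied by $H^0(\gamma)$ to give a
submodule $M\cdot H^0(\gamma)$ of $H^0(\lam+\gamma)$.

\begin{theo}\label{main}
Let $G$ be a simply connected simple algebraic group over an algebraically closed field
of characteristic $p>0$. Let $\lam,\gamma$ be dominant weights and let $M$ be a
submodule of $H^0(\lam)$. If $\xi\in C$ and $\xi'-\xi\in C$, then
$$\frac{\ch M(\xi)}{\chi_\lam(\xi)}\ \leq\
\frac{\ch\big(M\cdot H^0(\gamma)\big)(\xi')}{\chi_{\lam+\gamma}(\xi')}.$$
In particular, $\ch L(\lam)/\chi_\lam$ is non-decreasing on $C$ in every dominant
direction.
\end{theo}

If $\xi$ is a cocharacter, the numbers $(\mu,\xi)$ are the exponents of the eigenvalues
of the corresponding one-parameter torus. The next result thus says that these
eigenvalues are at least as dispersed on $L(\lam)$ as they are in characteristic zero.

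\begin{theo}\label{spread}
Let $G$ be as above, of rank $r$, and let $M$ be a non-zero submodule of $H^0(\lam)$,
for instance $M=L(\lam)$. Then the following hold:
\begin{enumerate}
\item[\rm(1)] $\displaystyle \frac{\ch M(\xi)}{\dim M}\geq
\frac{\chi_\lam(\xi)}{\dim H^0(\lam)}$ for every real vector $\xi$;
\medskip
\item[\rm(2)] $\displaystyle \frac1{\dim M}\sum_\mu \dim M_\mu\,(\mu,\mu)\geq
\frac{r}{\dim G}\,(\lam,\lam+2\rho)$.
\end{enumerate}
For a non-zero quotient of $H^0(\lam)$ the opposite inequalities hold.
\end{theo}

Both bounds are attained whenever $H^0(\lam)$ is irreducible, and (2) is then Dynkin's
formula for the index of a representation \cite{Dy}. In the same way, Frobenius's formula
for the character ratio of a transposition becomes a bound for all irreducible modular
representations of the symmetric groups (Corollary~\ref{sym}). Theorem~\ref{main} also
shows that $\dim L(\lam)/\dim H^0(\lam)$ can only increase when one passes to a Levi
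subgroup, or moves $\lam$ in a dominant direction inside its alcove
(Corollary~\ref{dims}).

Inequalities of the form (1) between two \emph{Weyl} characters are due to Sra \cite{Sra}
in type $A$; see McSwiggen and Novak \cite{MN} for other root systems. They do not give
Theorem~\ref{spread}, since $\ch L(\lam)$ is a combination of Weyl characters with
coefficients of both signs. Nor can one argue with the composition factors separately
(Remark~\ref{example}). We know of no earlier inequality of this kind for modular
characters.

When $L(\lam)$ is also a quotient of an induced module, Theorem~\ref{spread} bounds its
character from both sides. For $\GL_n$ the two bounds are often asymptotically equal, and
we then obtain the spectra of all semisimple elements, regular or not. Write $M_s(a)$ for
the $a$-eigenspace of an element $s$ on $M$.

\begin{theo}\label{gl}
For all $K,\ep>0$ there is $\delta>0$ with the following property. Let $F$ be an
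algebraically closed field of characteristic $p>0$, let $V=F^n$, and let $\lam$ be a
$p$-restricted partition of $k\leq Kn$ with at most $\delta n/p$ parts. Then
$$\left|\frac{\dim L(\lam)_s(a)}{\dim L(\lam)}-
\frac{\dim (V^{\otimes k})_s(a)}{n^k}\right|<\ep$$
for every semisimple $s\in\GL(V)$ and every $a\in F^\times$.
\end{theo}

For fixed $p$ and $k\to\infty$, almost all $p$-restricted partitions of $k$ satisfy the
condition on the number of parts (Remark~\ref{almost}).

The proof of Theorem~\ref{main} uses no information on decomposition numbers. We tensor
$M$ repeatedly with a fixed module and filter the result. The sections are submodules of
induced modules, indexed by lattice paths. We show in Section~\ref{sec:tensor} that they
grow when the path is moved away from the walls. The Frobenius morphism allows us to
change the scale without changing the problem, so that the paths become Brownian. The
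theorem then follows from a monotone coupling of two Brownian motions conditioned to stay
in $C$.

The connection between Weyl's formula and paths which stay in $C$ is known from the work
of Biane, Bougerol and O'Connell \cite{BBO} and of Lecouvey, Lesigne and Peign\'e
\cite{LLP}. The coupling is a version, for arbitrary root systems, of the gap
monotonicity of non-intersecting Brownian bridges proved by Aggarwal and Huang
\cite[Proposition 5.1]{AH}.

\medskip
{\bf Notation} Throughout, $F$ is algebraically closed of characteristic $p>0$, and all
modules are rational and finite-dimensional. Except in Section~\ref{sec:gl}, $G$ is a
simply connected simple algebraic group over $F$. We fix a maximal torus $T$, with weight
lattice $\Omega$, root system $\Phi$, simple roots $\al_1,\dots,\al_r$ and Weyl group $W$.
The set of dominant weights is $\Omega^+$, and $\rho$ is half the sum of the positive
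roots. The space $\Omega_{\mathbb R}=\Omega\otimes\mathbb R$ carries a $W$-invariant inner
product. We put $C=\{y\in\Omega_{\mathbb R}:(\al_i,y)\geq0\text{ for all }i\}$ and write
$C^\circ$ for its interior. Note that the relation $y'-y\in C$ is not the usual partial
ordering of weights.

Let $B\supset T$ be the Borel subgroup of the negative roots. For a $B$-module $A$, let
$H^0(A)$ be the $G$-module of regular maps $u:G\to A$ with $u(gb)=b^{-1}u(g)$ for
$b\in B$. The functor $H^0$ is left exact, with derived functors $H^i$. A weight is also
viewed as a one-dimensional $B$-module, so that $H^0(\lam)\subset F[G]$. For subspaces
$M,N$ of the integral domain $F[G]$, we write $M\cdot N$ for the span of the products.
If $q$ is a power of $p$, then $M^{[q]}=\{f^q:f\in M\}$.

The symbols $\Pr$ and $\EE$ denote probability and expectation. A \emph{coupling} of two
probability measures is a joint distribution having them as marginals.

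\section{Preliminaries}

We collect the facts on induced modules that will be used.

\begin{lemma}\label{facts}
Let $\lam,\gamma\in\Omega^+$ and let $q$ be a power of $p$.
\begin{enumerate}
\item[\rm(1)] $H^0(\nu)=0$ if $\nu\notin\Omega^+$. The character $\chi_\lam$ is given by
Weyl's formula, and $H^1(\lam)=0$. Every non-zero submodule of $H^0(\lam)$ contains
$L(\lam)$, and hence a non-zero vector of weight $\lam$.
\item[\rm(2)] $H^0(\lam)\cdot H^0(\gamma)=H^0(\lam+\gamma)$.
\item[\rm(3)] Multiplication is an isomorphism
$$H^0(\lam)^{[q]}\otimes H^0((q-1)\rho)\to H^0(q\lam+(q-1)\rho).$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) see \cite[II.2.3, 2.6, 4.5, 5.11]{Ja}, and for (2) see \cite[II.14.20]{Ja}. In
(3), $H^0(\lam)^{[q]}$ is a Frobenius twist of $H^0(\lam)$, so the two modules are
isomorphic by the theorem of Andersen and Haboush \cite[II.3.19]{Ja}. The multiplication
map is non-zero, and an induced module has only scalar endomorphisms \cite[II.2.8]{Ja}.
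\end{proof}

\begin{defn}
Let $\xi\in C^\circ$. For a submodule $M\subseteq H^0(\lam)$ and for
$x\in\Omega_{\mathbb R}$, put
$$h(M,\xi)=e^{-(\lam,\xi)}\ch M(\xi)\prod_{\al>0}\big(1-e^{-(\al,\xi)}\big),\qquad
\psi(x,\xi)=\sum_{w\in W}\det(w)\,e^{(wx-x,\xi)}.$$
\end{defn}

Weyl's formula says that $h(H^0(\lam),\xi)=\psi(\lam+\rho,\xi)$ for $\lam\in\Omega^+$.
In particular $\psi(\lam+\rho,\xi)>0$, the product over $\al>0$ equals $\psi(\rho,\xi)$,
and
\begin{equation}\label{ratio}
\frac{\ch M(\xi)}{\chi_\lam(\xi)}=\frac{h(M,\xi)}{\psi(\lam+\rho,\xi)}.
\end{equation}
Observe also that $\psi(qx,\xi/q)=\psi(x,\xi)$. The next lemma extends this change of
scale to submodules.

\begin{lemma}\label{scale}
Let $\lam,\gamma\in\Omega^+$, $\xi\in C^\circ$, and let $M$ be a submodule of $H^0(\lam)$.
For a power $q$ of $p$, put
$$M_q=M^{[q]}\cdot H^0((q-1)\rho)\ \subseteq\ H^0(q(\lam+\rho)-\rho).$$
Then $h(M_q,\xi/q)=h(M,\xi)$. Moreover, for every integer $m\geq0$,
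$$h\big(M_q\cdot H^0(q\gamma+m\rho),\,\xi/q\big)\leq
h\big(M\cdot H^0(\gamma),\xi\big)\,\frac{\psi((1+m/q)\rho,\xi)}{\psi(\rho,\xi)}.$$
\end{lemma}

\begin{proof}
We have $\ch M^{[q]}(\xi/q)=\ch M(\xi)$. By Lemma~\ref{facts}(3),
$M_q\cong M^{[q]}\otimes H^0((q-1)\rho)$, so
$$h(M_q,\xi/q)=e^{-(\lam,\xi)}\ch M(\xi)\,\psi(q\rho,\xi/q)=h(M,\xi).$$
Let $M'=M\cdot H^0(\gamma)$. By Lemma~\ref{facts}(2) and (3),
$$H^0((q-1)\rho)\cdot H^0(q\gamma+m\rho)=H^0(\gamma)^{[q]}\cdot H^0((q-1+m)\rho).$$
Hence $M_q\cdot H^0(q\gamma+m\rho)$ is a quotient of
$(M')^{[q]}\otimes H^0((q-1+m)\rho)$. The left-hand side of the required inequality is
therefore at most $e^{-(\lam+\gamma,\xi)}\ch M'(\xi)\,\psi((q+m)\rho,\xi/q)$, which is
the right-hand side.
\end{proof}

\section{Sections of tensor products}\label{sec:tensor}

Let $E$ be the adjoint module, of dimension $d$. Fix a complete flag of $B$-submodules
$0=E_0\subset E_1\subset\dots\subset E_d=E$, and let $\beta_i$ be the weight of
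$E_i/E_{i-1}$. By $W$-invariance there is $\kappa>0$ such that
\begin{equation}\label{kappa}
\sum_i\beta_i=0,\qquad \frac1d\sum_i(\beta_i,y)^2=\kappa\,(y,y)\quad
\text{for all }y\in\Omega_{\mathbb R}.
\end{equation}
Fix also an integer $c$ such that $c\rho+\beta_i-\beta_j$ is dominant for all $i,j$.

We identify $H^0(\lam\otimes E)$ with $H^0(\lam)\otimes E$ by the tensor identity, which
sends $u$ to the map $g\mapsto gu(g)$. This module is filtered by the submodules
$H^0(\lam\otimes E_i)$, and there are exact sequences
$$0\to H^0(\lam\otimes E_{i-1})\to H^0(\lam\otimes E_i)
\xrightarrow{\ \pi_i\ }H^0(\lam+\beta_i).$$

\begin{defn}
For a submodule $M\subseteq H^0(\lam)$ and $1\leq i\leq d$, put
$$M[i]=\pi_i\big((M\otimes E)\cap H^0(\lam\otimes E_i)\big)\subseteq H^0(\lam+\beta_i).$$
For a word $\bi=(i_1,\dots,i_n)$, put $M[\bi]=M[i_1]\cdots[i_n]$. A \emph{$\xi$-random
word} is one whose letters are independent, the letter $i$ having probability
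$e^{(\beta_i,\xi)}/\ch E(\xi)$.
\end{defn}

Clearly $M\subseteq N$ implies $M[\bi]\subseteq N[\bi]$.

\begin{lemma}\label{mean}
Let $\xi\in C^\circ$ and let $\bi$ be a $\xi$-random word of length $n$. Then
$h(M,\xi)=\EE\,h(M[\bi],\xi)$.
\end{lemma}

\begin{proof}
The modules $M[i]$ are the sections of a filtration of $M\otimes E$, so
$\ch M\cdot\ch E=\sum_i\ch M[i]$. This is the case $n=1$, and the rest follows by
induction.
\end{proof}

The following result compares sections with different indices. It is the main algebraic
step of the proof.

\begin{propo}\label{key}
Let $M$ be a submodule of $H^0(\lam)$ and let $\eta$ be a weight in $c\rho+C$. Then, for
all $i$ and $j$,
$$M[i]\cdot H^0(\eta+\beta_j-\beta_i)\subseteq\big(M\cdot H^0(\eta)\big)[j].$$
\end{propo}

\begin{proof}
Consider the $B$-submodule
$$A=\{a\in\End(E):aE_i\subseteq E_j,\ aE_{i-1}\subseteq E_{j-1}\}$$
of $\End(E)$. It maps onto ${\rm Hom}(E_i/E_{i-1},E_j/E_{j-1})$, which is one-dimensional
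of weight $\beta_j-\beta_i$. Let $A'$ be the kernel. By the choice of $c$, all weights of
$\eta\otimes A'$ are dominant, so $H^1(\eta\otimes A')=0$ by Lemma~\ref{facts}(1). Hence
every $f\in H^0(\eta+\beta_j-\beta_i)$ lifts to some $a\in H^0(\eta\otimes A)$.

Let $u\in(M\otimes E)\cap H^0(\lam\otimes E_i)$, and define $v(g)=a(g)u(g)$. Then
$v\in H^0((\lam+\eta)\otimes E_j)$ and $\pi_j(v)=f\,\pi_i(u)$. Furthermore,
$$gv(g)=\big(ga(g)g^{-1}\big)\big(gu(g)\big).$$
As functions of $g$, the matrix entries of $ga(g)g^{-1}$ lie in $H^0(\eta)$, and the
coordinates of $gu(g)$ lie in $M$. So $v\in(M\cdot H^0(\eta))\otimes E$, and
$f\,\pi_i(u)\in(M\cdot H^0(\eta))[j]$ as required.
\end{proof}

\begin{corol}\label{words}
Let $\bi,\bj$ be words of length $n$, and let $\eta_0,\dots,\eta_n$ be weights in
$c\rho+C$ such that $\eta_k-\eta_{k-1}=\beta_{j_k}-\beta_{i_k}$ for all $k$. Put
$N=M\cdot H^0(\eta_0)$. If $M[\bi]\neq0$, then
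$$h(N[\bj],\xi)\geq\psi(\eta_n+\rho,\xi)\quad\text{for all }\xi\in C^\circ.$$
\end{corol}

\begin{proof}
By Proposition~\ref{key} and induction on $n$, we have
$N[\bj]\supseteq M[\bi]\cdot H^0(\eta_n)$. Let $\nu$ be the weight with
$M[\bi]\subseteq H^0(\nu)$, so that $N[\bj]\subseteq H^0(\nu+\eta_n)$. By
Lemma~\ref{facts}(1), $M[\bi]$ contains a non-zero function of weight $\nu$.
Multiplication by this function is injective, whence
$\ch N[\bj](\xi)\geq e^{(\nu,\xi)}\chi_{\eta_n}(\xi)$.
\end{proof}

\section{Brownian motion in the Weyl chamber}

For $\tau>0$, consider the space of continuous paths
$\om:[0,\tau]\to\Omega_{\mathbb R}$ with $\om(0)=0$, with the uniform norm. Let $P_\xi$ be
the law on this space of standard Brownian motion with drift $\xi$. For $x\in C^\circ$, put
$$S_x=\{\om: x+\om(t)\in C\text{ for all }t\in[0,\tau]\}.$$
Then $P_\xi(S_x)>0$. The boundary of $S_x$ has $P_\xi$-measure zero, since the minimum of
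each $(\al_i,\om(t))$ over $[0,\tau]$ has no atoms. The first lemma is known (see
\cite[\S5]{BBO}); we include the short proof.

\begin{lemma}\label{stay}
Let $x,\xi\in C^\circ$. Then $P_\xi(S_x)$ decreases to $\psi(x,\xi)$ as $\tau\to\infty$.
In particular $\psi(x,\xi)\leq1$. Moreover, $\psi(y,\xi)\to1$ as
$\min_i(\al_i,y)\to\infty$.
\end{lemma}

\begin{proof}
We have $\psi(y,\xi)=\sum_w\det(w)e^{(y,w\xi-\xi)}$. For $w\neq1$, the vector $\xi-w\xi$
is a non-zero non-negative combination of simple roots. This gives the last claim, and
shows that $\psi(\cdot,\xi)$ is bounded on $C$. This function vanishes on the walls and is
annihilated by $\frac12\Delta+(\xi,\nabla)$. So $\psi(x+\om(t),\xi)$, stopped when
$x+\om(t)$ first meets a wall, is a bounded martingale. As $\om(t)/t\to\xi$ almost
surely, it converges to the indicator of the event that no wall is ever met.
\end{proof}

\begin{propo}\label{couple}
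Let $x,x'\in C^\circ$, and suppose that $x'-x\in C$ and $\xi'-\xi\in C$. Then there is a
coupling $(\om,\om')$ of $P_\xi(\,\cdot\mid S_x)$ and $P_{\xi'}(\,\cdot\mid S_{x'})$ such
that, almost surely,
$$(x'+\om'(t))-(x+\om(t))\in C\quad\text{for all }t\in[0,\tau].$$
\end{propo}

\begin{proof}
The required relation is closed. So the existence of such a coupling is preserved under
weak limits of the two marginals, by tightness. We may therefore begin with discrete time
and soft walls.

Let $n\geq1$, $\delta=\tau/n$ and $a>0$. Choose a convex $C^2$ function $v$ on
$\mathbb R$, with $v''$ bounded, which is zero on $[0,\infty)$ and positive elsewhere. For
$y=(y_1,\dots,y_n)\in\Omega_{\mathbb R}^n$, put $y_0=x$ and
$$U(y)=\sum_{k=1}^n\frac{|y_k-y_{k-1}|^2}{2\delta}-(\xi,y_n)
+a\sum_{k=1}^n\sum_{i=1}^r v\big((\al_i,y_k)\big).$$
Define $\widetilde U$ in the same way from $x',\xi'$. These functions are strongly convex
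and have Lipschitz gradients. Hence the solutions of the Langevin equations
$$dY=-\nabla U(Y)\,ds+\sqrt2\,d\mathcal B,\qquad
d\widetilde Y=-\nabla\widetilde U(\widetilde Y)\,ds+\sqrt2\,d\mathcal B$$
converge in law, as $s\to\infty$, to the probability measures with densities proportional
to $e^{-U}$ and $e^{-\widetilde U}$. We use the same Brownian motion $\mathcal B$ and the
same initial point in both equations.

Put $z_{k,j}=(\al_j,\widetilde Y_k-Y_k)$ for $1\leq k\leq n$, and
$z_{0,j}=(\al_j,x'-x)\geq0$. The noise cancels in the difference, and we obtain
$$\frac{dz_{k,j}}{ds}=D_{k,j}-a\sum_i(\al_j,\al_i)\,b_{k,i}(s)\,z_{k,i}.$$
Here $b_{k,i}(s)\geq0$ is the mean of $v''$ between $(\al_i,Y_k)$ and
$(\al_i,\widetilde Y_k)$, and
$$D_{k,j}=\frac{z_{k-1,j}-2z_{k,j}+z_{k+1,j}}{\delta}\ \ (k<n),\qquad
D_{n,j}=\frac{z_{n-1,j}-z_{n,j}}{\delta}+(\al_j,\xi'-\xi).$$
As $(\al_j,\al_i)\leq0$ for $i\neq j$, this is a linear system $\dot z=Q(s)z+g$, where
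$Q(s)$ is bounded and continuous with non-negative off-diagonal entries, and $g$ has
non-negative entries. Such a system preserves the non-negative orthant. Since $z(0)=0$,
we have $\widetilde Y_k(s)-Y_k(s)\in C$ for all $k$ and $s$.

Let $s\to\infty$, and then $a\to\infty$. The law of $Y$ becomes that of
$(x+\om(k\delta))_{k}$ under $P_\xi$, conditioned on all these $n$ points lying in $C$.
The same holds for $\widetilde Y$, with $x'$ and $\xi'$. Interpolate both sequences
linearly, and add to both the same independent Brownian bridges on the intervals
$[(k-1)\delta,k\delta]$. The difference of the resulting paths lies in $C$, as $C$ is
convex. This proves the assertion for the measures conditioned only at the times
$k\delta$. As $n\to\infty$ through the powers of $2$, the conditioning events decrease to
$S_x$ and $S_{x'}$, and the result follows.
\end{proof}

We now attach paths to words. Given $\tau$ and a large power $q$ of $p$, let
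$n=\lfloor\tau q^2/\kappa\rfloor$. For a word $\bi$ of length $n$, let $\om_\bi$ be the
piecewise linear path with
$$\om_\bi(k\tau/n)=(\beta_{i_1}+\dots+\beta_{i_k})/q\qquad(0\leq k\leq n).$$

\begin{lemma}\label{donsker}
Let $x\in C^\circ$ and let $\bi$ be a $(\xi/q)$-random word of length $n$. As
$q\to\infty$, we have $\Pr(\om_\bi\in S_x)\to P_\xi(S_x)$, and the law of $\om_\bi$
conditioned on $S_x$ converges weakly to $P_\xi(\,\cdot\mid S_x)$.
\end{lemma}

\begin{proof}
The vectors $\beta_{i_k}$ are independent and bounded. By \eqref{kappa}, they have mean
$\kappa\xi/q+O(q^{-2})$ and covariance $\kappa\,{\rm Id}+O(q^{-1})$. So the law of
$\om_\bi$ tends to $P_\xi$, by Donsker's theorem for triangular arrays. Both claims follow,
since $S_x$ has positive measure and its boundary has measure zero.
\end{proof}

\section{Proofs of Theorems~\ref{main} and \ref{spread}}

\begin{proof}[Proof of Theorem~$\ref{main}$]
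We may assume that $M\neq0$ and, by continuity, that $\xi$ and $\xi'-\xi$ lie in
$C^\circ$. Put
$$x=\lam+\rho,\qquad x'=x+\gamma,\qquad M'=M\cdot H^0(\gamma),\qquad
R=\frac{h(M,\xi)}{\psi(x,\xi)}\in(0,1].$$
By \eqref{ratio}, we have to show that $h(M',\xi')\geq R\,\psi(x',\xi')$. Fix
$0<\ep<R/3$.

\smallskip
\emph{Step 1: the choice of $\tau$.} By Lemma~\ref{stay}, there is $b>0$ such that
$\psi(y,\xi')\geq1-\ep$ for all $y\in b\rho+C$. Let $\mathcal O$ be the open set of pairs
of paths $(\om,\om')$ such that
\begin{align}
\gamma+\om'(t)-\om(t)&\in-\tfrac\ep2\rho+C^\circ\quad\text{for all }t\in[0,\tau],
\label{o1}\\
\gamma+\om'(\tau)-\om(\tau)&\in b\rho+C^\circ.\label{o2}
\end{align}
Under the coupling of Proposition~\ref{couple}, condition \eqref{o1} holds almost surely.
By Lemma~\ref{stay}, $P_\xi(S_x)$ and $P_{\xi'}(S_{x'})$ are bounded away from zero
uniformly in $\tau$. So under the conditioned laws we still have $\om(\tau)/\tau\to\xi$
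and $\om'(\tau)/\tau\to\xi'$ in probability as $\tau\to\infty$. As $\xi'-\xi\in C^\circ$,
we can fix $\tau$ so large that the coupling gives $\mathcal O$ probability greater than
$1-\ep$, and that $P_\xi(S_x)<(1+\ep)\psi(x,\xi)$.

\smallskip
\emph{Step 2: coupling the words.} Let $q$ be a large power of $p$ and
$n=\lfloor\tau q^2/\kappa\rfloor$. Let $\bi$ be a $(\xi/q)$-random word and $\bj$ a
$(\xi'/q)$-random word, both of length $n$. By Lemma~\ref{stay} and \eqref{ratio}, all
values of $h$ lie in $[0,1]$. So Lemmas~\ref{scale} and \ref{mean} give
$$h(M,\xi)=h(M_q,\xi/q)=\EE\,h(M_q[\bi],\xi/q)\leq\Pr(M_q[\bi]\neq0).$$
If $M_q[\bi]\neq0$, then all the intermediate modules $M_q[i_1]\cdots[i_k]$ are non-zero.
So all the weights $q(x+\om_\bi(k\tau/n))-\rho$ are dominant, and $\om_\bi\in S_x$. By
Lemma~\ref{donsker}, for large $q$ we get
\begin{equation}\label{alive}
\Pr\big(M_q[\bi]\neq0\ \big|\ \om_\bi\in S_x\big)\geq
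\frac{h(M,\xi)}{(1+\ep)\psi(x,\xi)}\geq R-\ep.
\end{equation}

If two sequences of probability measures on a Polish space converge weakly, then every
coupling of their limits is a weak limit of couplings of their terms. (Apply Skorokhod's
representation theorem to each sequence, and glue along the given coupling.) So, for large
$q$, Lemma~\ref{donsker} yields a coupling of $\om_\bi$, conditioned on $S_x$, with
$\om_\bj$, conditioned on $S_{x'}$, which gives the open set $\mathcal O$ probability
greater than $1-\ep$. We lift it to the words by choosing each word according to its
conditional law given its path. By \eqref{alive}, the event
\begin{equation}\label{good}
(\om_\bi,\om_\bj)\in\mathcal O\quad\text{and}\quad M_q[\bi]\neq0
\end{equation}
has probability at least $R-2\ep$ under this coupling.

\smallskip
\emph{Step 3: comparing the sections.} Put $m=\lceil\ep q\rceil$ and
$N=M_q\cdot H^0(q\gamma+m\rho)$. Suppose that \eqref{good} holds, and consider the weights
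$$\eta_k=m\rho+q\big(\gamma+\om_\bj(k\tau/n)-\om_\bi(k\tau/n)\big)\qquad(0\leq k\leq n).$$
We have $\eta_0=q\gamma+m\rho$. By \eqref{o1}, every $\eta_k$ lies in
$\frac{\ep q}2\rho+C$, which is contained in $c\rho+C$ for large $q$. By \eqref{o2},
$(\eta_n+\rho)/q\in b\rho+C$. Corollary~\ref{words}, applied to $M_q$, now gives
$$h(N[\bj],\xi'/q)\geq\psi\big((\eta_n+\rho)/q,\xi'\big)\geq1-\ep.$$
So this inequality holds with probability at least $R-2\ep$, given that
$\om_\bj\in S_{x'}$. As $h$ is non-negative, Lemma~\ref{mean} implies that
$$h(N,\xi'/q)\geq\Pr(\om_\bj\in S_{x'})\,(R-2\ep)(1-\ep).$$
We bound the left-hand side by Lemma~\ref{scale} and let $q\to\infty$. By
Lemmas~\ref{donsker} and \ref{stay},
$$h(M',\xi')\,\frac{\psi((1+\ep)\rho,\xi')}{\psi(\rho,\xi')}\geq
\psi(x',\xi')(R-2\ep)(1-\ep).$$
Letting $\ep\to0$ proves the inequality. The last assertion of the theorem is the case
$M=L(\lam)$, $\gamma=0$.
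\end{proof}

\begin{proof}[Proof of Theorem~$\ref{spread}$]
Both sides of (1) are $W$-invariant, so we may take $\xi\in C$. Then (1) is
Theorem~\ref{main} for $\gamma=0$ and the pair of points $0,\xi$. The two sides of (1)
have value $1$ and gradient $0$ at the origin. Comparing the quadratic terms, we see that
the mean of $(\mu,\xi)^2$ over the weights of $M$ is at least the corresponding mean for
$H^0(\lam)$. By Dynkin's formula \cite{Dy}, the latter is
$(\xi,\xi)(\lam,\lam+2\rho)/\dim G$. Summing over an orthonormal basis gives (2).

Finally, a mean over the weights of $H^0(\lam)$ is a convex combination of the means for a
submodule and for the corresponding quotient. This gives the last claim.
\end{proof}

\begin{remk}\label{example}
A composition factor of $H^0(\lam)/L(\lam)$ need not satisfy the inequalities for
quotients. Let $G=\SL_2$ and $p=2$, and identify weights with integers. The mean of $\mu^2$
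is $40$ for $H^0(10)$ and $68$ for its socle $L(10)$. For its composition factor $L(8)$
the mean is $64$.
\end{remk}

\begin{corol}\label{dims}
Let $\lam\in\Omega^+$.
\begin{enumerate}
\item[\rm(1)] Let $J$ be a set of simple roots, generating the subsystem $\Phi_J$, and let
$L_J(\lam)$ be the irreducible module of highest weight $\lam$ for the corresponding Levi
subgroup. Then
$$\dim L(\lam)\leq\dim L_J(\lam)\prod_{\al>0,\ \al\notin\Phi_J}
\frac{(\lam+\rho,\al)}{(\rho,\al)}.$$
\item[\rm(2)] If $\gamma\in\Omega^+$, and $\lam$ and $\lam+\gamma$ lie in the same facet
for the dot action of the affine Weyl group, then
$$\frac{\dim L(\lam)}{\dim H^0(\lam)}\leq
\frac{\dim L(\lam+\gamma)}{\dim H^0(\lam+\gamma)}.$$
\end{enumerate}
\end{corol}

\begin{proof}
(1) Let $\xi\in C$ be orthogonal to precisely those simple roots which lie in $J$. As
$t\to\infty$, only the weights in $\lam+\mathbb ZJ$ contribute to the limit of
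$\ch L(\lam)(t\xi)/\chi_\lam(t\xi)$. By \cite[II.2.11, 5.21]{Ja}, the sums of these weight
spaces in $L(\lam)$ and $H^0(\lam)$ are $L_J(\lam)$ and the induced module for the Levi
subgroup, respectively. The limit is at least the value at $t=0$, and Weyl's dimension
formula gives the claim.

(2) The map $L(\lam)\otimes H^0(\gamma)\to H^0(\lam+\gamma)$ factors through the direct
summand belonging to the linkage class of $\lam+\gamma$. By the translation principle
\cite[II.7.6, 7.15]{Ja}, this summand is $L(\lam+\gamma)$. So
$L(\lam)\cdot H^0(\gamma)=L(\lam+\gamma)$, and we apply Theorem~\ref{main} with
$\xi=\xi'=0$.
\end{proof}

\section{Proof of Theorem~\ref{gl}}\label{sec:gl}

In this section $G=\GL_n(F)$, and $\lam$ is a partition of $k$ with $\ell\leq n$ parts. It
is \emph{$p$-restricted} if $\lam_i-\lam_{i+1}<p$ for $1\leq i\leq\ell$, where
$\lam_{\ell+1}=0$. Equivalently, the conjugate partition $\lam'$ is $p$-regular. Let
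$c(\lam)$ be the sum of the contents $j-i$ of the boxes $(i,j)$ of $\lam$. A \emph{random
weight} of a module $M$ takes the value $\mu\in\mathbb Z^n$ with probability
$\dim M_\mu/\dim M$.

All weights of $H^0(\lam)$ have coordinate sum $k$, so Theorem~\ref{spread} for $\SL_n$
applies to $\GL_n$. For the restrictions of the weights to $\SL_n$ we have
$(\mu,\mu)=\sum\mu_i^2-k^2/n$ and $(\lam,\lam+2\rho)=nk+2c(\lam)-k^2/n$. Thus
Theorem~\ref{spread}(2) takes the form
\begin{equation}\label{second}
\EE\sum_i\mu_i(\mu_i-1)\geq\frac{k(k-1)+2c(\lam)}{n+1}
\end{equation}
for a random weight $\mu$ of a non-zero submodule of $H^0(\lam)$. The inequality is
reversed for a quotient.

\subsection{Two lemmas}

The first lemma is a consequence of known results.

\begin{lemma}\label{mull}
Let $\lam$ be $p$-restricted. Then $L(\lam)$ is a quotient of $H^0(\nu)$ for a partition
$\nu$ of $k$ with at most $\ell$ parts and with $\lam_1\leq\nu_1\leq p\ell$.
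\end{lemma}

\begin{proof}
Let $\nu$ be the Mullineux conjugate of $\lam'$. If $n\geq k$, the indecomposable tilting
module of highest weight $\nu$ is the injective hull of $L(\lam)$ among polynomial modules
\cite[\S4.3]{Do}. Being self-dual under contravariant duality, it has simple head
$L(\lam)$, and so does its quotient $H^0(\nu)$. In particular $\nu$ dominates $\lam$, so
$\nu_1\geq\lam_1$ and $\nu$ has at most $\ell$ parts. For $\ell\leq n<k$, apply the exact
truncation functor of \cite[\S6.5]{Gr}.

By Mullineux's algorithm \cite{FK}, $\lam'$ and $\nu$ are exhausted by the same number of
successive removals of $p$-rims. Each removal takes at least one and at most $p$ boxes from
the first row. As $\lam'_1=\ell$, we get $\nu_1\leq p\ell$.
\end{proof}

\begin{lemma}\label{perm}
Let $n\geq4$, let $z_1,\dots,z_n$ be complex numbers of modulus $1$, and let $b$ be the
mean of $|z_i-z_j|^2$ over all $i\neq j$. For $\mu\in\mathbb Z^n$, put
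$\phi(\mu)=\EE\prod_i z_{\sigma(i)}^{\mu_i}$, where $\sigma$ is a uniformly random
permutation.
\begin{enumerate}
\item[\rm(1)] If $\sum\mu_i=\sum\tilde\mu_i$, then
$|\phi(\mu)-\phi(\tilde\mu)|^2\leq5b\sum(\mu_i-\tilde\mu_i)^2$.
\item[\rm(2)] Suppose that $\mu$ has at least $m$ entries equal to $0$ and at least $m$
equal to $1$, where $mb>0$. Then $|\phi(\mu)|\leq e^{-mb/16}+O(1/(mb)+1/n)$, with an
absolute implied constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both sides are unchanged if all $z_i$ are divided by one of them. So we may assume that
$\sum|z_i-1|^2\leq nb$. Let $\theta_i\in[-\pi,\pi]$ be the argument of $z_i$, so that
$\sum\theta_i^2\leq\pi^2nb/4$, and let $\bar\theta$ be the mean of the $\theta_i$. Put
$d_i=\mu_i-\tilde\mu_i$. As $\sum d_i=0$,
$$|\phi(\mu)-\phi(\tilde\mu)|^2\leq\EE\Big(\sum_i d_i\theta_{\sigma(i)}\Big)^2
=\frac{\sum d_i^2\,\sum(\theta_i-\bar\theta)^2}{n-1}\leq5b\sum d_i^2.$$

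(2) We may assume that $\mu_{2t-1}=0$ and $\mu_{2t}=1$ for $t\leq m$. Put
$y_t=|z_{\sigma(2t-1)}-z_{\sigma(2t)}|^2$ and $Y=y_1+\dots+y_m$. Averaging first over the
group generated by the transpositions $(2t-1,2t)$, we find that
$$|\phi(\mu)|\leq\EE\prod_{t\leq m}\tfrac12|z_{\sigma(2t-1)}+z_{\sigma(2t)}|
=\EE\prod_{t\leq m}(1-y_t/4)^{1/2}\leq\EE\,e^{-Y/8}.$$
Now $\EE Y=mb$ and $\EE y_t^2\leq4b$. For $t\neq t'$,
$$\EE\,y_ty_{t'}\leq\frac{(n(n-1)b)^2}{n(n-1)(n-2)(n-3)}=b^2(1+O(1/n)).$$
So $Y$ has variance $O(mb+m^2b^2/n)$, and Chebyshev's inequality gives
$\Pr(Y<mb/2)=O(1/(mb)+1/n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{gl}}

Consider a sequence of triples $(F,n,\lam)$ with $\lam$ $p$-restricted, $1\leq k\leq Kn$
and $p\ell/n\to0$. Then $n\to\infty$. It suffices to show that the difference in the
theorem tends to $0$ uniformly in $s$ and $a$. Passing to subsequences, we may assume that
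$k/n\to\gamma\in[0,K]$. Let $\mu$ and $\tilde\mu$ be independent random weights of
$L(\lam)$ and $V^{\otimes k}$. Let $N_j$ and $\tilde N_j$ be the numbers of their entries
equal to $j$.

\smallskip
\emph{Step 1: the shape of a random weight.} Put
$u_j=je^{-\gamma}\gamma^{j-1}/(j-1)!$ for $j\geq1$, so that $\sum u_j=1+\gamma$. We claim
that, in probability,
\begin{equation}\label{shape}
N_0/n\to e^{-\gamma}\qquad\text{and}\qquad\sum_{j\geq1}|j^2N_j/k-u_j|\to0.
\end{equation}
Let $\nu$ be as in Lemma~\ref{mull}. Then $c(\nu)\leq k\nu_1=o(kn)$, so the reverse of
\eqref{second} for $\nu$ gives
\begin{equation}\label{upper}
\EE\sum_{j\geq1}j(j-1)N_j/k\leq\gamma+o(1).
\end{equation}
Note that $\sum jN_j=k$. If $\gamma=0$, then \eqref{shape} follows at once from
\eqref{upper} and $N_0\geq n-k$.

Let $\gamma>0$. For a partition $\pi$ of $k$, let $\Lambda_\pi(\xi_1,\xi_2)$ be the Laplace
transform of the first two coordinates of a random weight of $H^0(\pi)$. By
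Theorem~\ref{spread},
\begin{equation}\label{sandwich}
\Lambda_\lam(\xi_1,\xi_2)\leq\EE\,e^{\xi_1\mu_1+\xi_2\mu_2}\leq\Lambda_\nu(\xi_1,\xi_2).
\end{equation}
All rows and columns of $\lam$ and $\nu$ have length $o(n)$. For such partitions, a theorem
of Vershik and Kerov (see \cite[Theorem 1.1]{OO}) states that the first two coordinates of
a random weight of the induced module converge in law to two independent Poisson variables
of mean $\gamma$.

Normalized Schur functions of positive variables increase with the dominance order
\cite{Sra}, so $\Lambda_\lam,\Lambda_\nu\leq\Lambda_{(k)}$. The proportion of monomials of
degree $k$ divisible by the $j$th power of a given variable is at most $(k/(k+n-1))^j$.
So $\Lambda_{(k)}$ is uniformly bounded near the origin. It follows that both ends of
\eqref{sandwich} converge near the origin to the Laplace transform of the Poisson pair.
Hence $(\mu_1,\mu_2)$ converges in law to this pair.

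The law of $\mu$ is invariant under permutations. Computing the first two moments of $N_j$,
we get $N_j/n\to e^{-\gamma}\gamma^j/j!$ in probability for each $j\geq0$. So
$j^2N_j/k\to u_j$ for each $j\geq1$. Finally,
$$\EE\sum_j|j^2N_j/k-u_j|=2\,\EE\sum_j\max(u_j-j^2N_j/k,0)+\EE\sum_j(j^2N_j/k-u_j).$$
The first term tends to $0$ by dominated convergence, and the second is at most $o(1)$ by
\eqref{upper}. This proves \eqref{shape}.

The vector $\tilde\mu$ is multinomial. It satisfies \eqref{upper}, and its first two
coordinates have the same Poisson limit. So \eqref{shape} holds for the $\tilde N_j$ as
well.

\smallskip
\emph{Step 2: characters on the compact torus.} We claim that
\begin{equation}\label{torus}
\sup_{|z_1|=\dots=|z_n|=1}\Big|\EE\prod_i z_i^{\mu_i}-\EE\prod_i z_i^{\tilde\mu_i}\Big|\to0.
\end{equation}
Choose a point $z$ for each term of the sequence, and let $\phi$ and $b$ be as in
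Lemma~\ref{perm}. Let $\mu^*,\tilde\mu^*$ be the decreasing rearrangements of
$\mu,\tilde\mu$. The difference in \eqref{torus} is
$\EE(\phi(\mu^*)-\phi(\tilde\mu^*))$, and $|\phi|\leq1$. We may assume that $kb$ is either
bounded or tends to infinity. We have
$$\sum_i(\mu^*_i-\tilde\mu^*_i)^2\leq\sum_i\big|(\mu^*_i)^2-(\tilde\mu^*_i)^2\big|
=\sum_{t\geq1}(2t-1)\Big|\sum_{j\geq t}(N_j-\tilde N_j)\Big|
\leq\sum_j j^2|N_j-\tilde N_j|,$$
which is $o(k)$ in probability by \eqref{shape}. If $kb$ is bounded, the claim follows from
Lemma~\ref{perm}(1). By \eqref{shape} again, there is a constant $c_0>0$ such that
$N_0,N_1,\tilde N_0,\tilde N_1\geq c_0k$ with probability tending to $1$. If $kb\to\infty$,
then $\phi(\mu^*)$ and $\phi(\tilde\mu^*)$ both tend to $0$ in probability, by
Lemma~\ref{perm}(2) with $m=\lceil c_0k\rceil$. This proves \eqref{torus}.

\smallskip
\emph{Step 3: eigenvalues.} Let $s={\rm diag}(s_1,\dots,s_n)$, and let $\Gamma$ be the
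subgroup of $F^\times$ generated by $a$ and the $s_i$. Integrating over the compact group of
unitary characters $\zeta$ of $\Gamma$, with respect to its Haar probability measure, we
have
$$\frac{\dim L(\lam)_s(a)}{\dim L(\lam)}=\Pr\Big(\prod_i s_i^{\mu_i}=a\Big)
=\int\overline{\zeta(a)}\ \EE\prod_i\zeta(s_i)^{\mu_i}\,d\zeta.$$
The same formula holds for $V^{\otimes k}$ and $\tilde\mu$. So the theorem follows from
\eqref{torus}.\qed

\begin{remk}\label{almost}
(1) Fix $p$, and let $P(k)$ be the number of $p$-restricted partitions of $k$. It is
classical that $\log P(k)$ is asymptotic to a positive multiple of $\sqrt k$. Let
$\delta'>0$. Deleting the first column shows that at most
$\sum_{j\leq(1-\delta')k}P(j)=o(P(k))$ of these partitions have more than $\delta'k$ parts.
So Theorem~\ref{gl} applies to almost all of them.

(2) For example, let $s={\rm diag}(a,1,\dots,1)$ with $a$ of order $m$, and let
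$k/n\to\gamma$ and $p\ell/n\to0$. Then the proportion of the eigenvalues of $s$ on $L(\lam)$
equal to $a^i$ tends to $e^{-\gamma}\sum\gamma^j/j!$, where the sum is over the $j\geq0$
with $j\equiv i\pmod m$.
\end{remk}

We end with the application to the symmetric group $\mathfrak S_k$. By Frobenius's formula,
the ordinary irreducible character labelled by $\lam$ has ratio $c(\lam)/\binom k2$ at a
transposition.

\begin{corol}\label{sym}
Let $\lam$ be a $p$-regular partition of $k\geq2$, let $D^\lam$ be the corresponding
irreducible $F\mathfrak S_k$-module, and let $t$ be a transposition. Then
$$\frac{\dim\,(1-t)D^\lam}{\dim D^\lam}\geq\frac12-\frac{c(\lam)}{k(k-1)}.$$
If $p$ is odd, $\varphi^\lam$ is the Brauer character of $D^\lam$, and $\lam^*$ is the
Mullineux conjugate of $\lam$, then
$$-c(\lam^*)\leq\binom k2\frac{\varphi^\lam(t)}{\varphi^\lam(1)}\leq c(\lam).$$
\end{corol}

\begin{proof}
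Let $n\geq k$ and $L=L(\lam')$. Let $X_1$ and $X_2$ be the weight spaces of $L$ for
$(1^k)$ and $(2,0,1^{k-2})$, of dimensions $d_1$ and $d_2$. Then
$X_1\cong D^\lam\otimes{\rm sgn}$, the module $L$ is both a submodule and a quotient of
$V^{\otimes k}$, and its weight multiplicities do not depend on $n$ \cite[Chapter 6]{Gr}.

The root vector $e_{12}$ of the Lie algebra maps $X_1$ onto $X_2$, and $e_{21}$ maps $X_2$
injectively into $X_1$. Their composite on $X_1$ is $1+t$, where $t=(1,2)$. Indeed, all
three statements are clear for $V^{\otimes k}$, and so they hold for $L$. Hence
$d_2=\dim(1-t)D^\lam$.

As $n\to\infty$, we have $\dim L=d_1\binom nk+O(n^{k-1})$ and
$$\sum_\mu\dim L_\mu\sum_i\mu_i(\mu_i-1)=2d_2(k-1)\binom n{k-1}+O(n^{k-2}).$$
Multiply \eqref{second} for $\lam'$ by $n$ and pass to the limit. As $c(\lam')=-c(\lam)$,
we get $2k(k-1)d_2/d_1\geq k(k-1)-2c(\lam)$, which is the first claim. For odd $p$ we have
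$\varphi^\lam(t)=d_1-2d_2$, and this gives the upper bound. The lower bound is the upper
bound for $D^{\lam^*}\cong D^\lam\otimes{\rm sgn}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} A. Aggarwal and J. Huang, Strong characterization for the Airy line ensemble,
arXiv:2308.11908.

\bibitem{AJS} H. H. Andersen, J. C. Jantzen and W. Soergel, Representations of quantum
groups at a $p$th root of unity and of semisimple groups in characteristic $p$:
independence of $p$, Ast\'erisque 220 (1994).

\bibitem{BBO} P. Biane, P. Bougerol and N. O'Connell, Littelmann paths and Brownian paths,
Duke Math. J. 130 (2005), 127--167.

\bibitem{Do} S. Donkin, \emph{The $q$-Schur algebra}, London Math. Soc. Lecture Note Ser.
253, Cambridge Univ. Press, 1998.

\bibitem{Dy} E. B. Dynkin, Semisimple subalgebras of semisimple Lie algebras, Amer. Math.
Soc. Transl. (2) 6 (1957), 111--244.

\bibitem{FK} B. Ford and A. S. Kleshchev, A proof of the Mullineux conjecture, Math. Z. 226
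(1997), 267--308.

\bibitem{Gr} J. A. Green, \emph{Polynomial representations of $\GL_n$}, Lecture Notes in
Math. 830, Springer, 1980.

\bibitem{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition,
Amer. Math. Soc., 2003.

\bibitem{LLP} C. Lecouvey, E. Lesigne and M. Peign\'e, Random walks in Weyl chambers and
crystals, arXiv:1010.2341.

\bibitem{MN} C. McSwiggen and J. Novak, Majorization and spherical functions,
arXiv:2006.08541.

\bibitem{OO} A. Okounkov and G. Olshanski, Asymptotics of Jack polynomials as the number of
variables goes to infinity, arXiv:q-alg/9709011.

\bibitem{Pr} A. A. Premet, Weights of infinitesimally irreducible representations of
Chevalley groups over a field of prime characteristic, Math. USSR-Sb. 61 (1988), 167--183.

\bibitem{Re} A.-M. Retegan, Minimum codimension of eigenspaces in irreducible
representations of simple linear algebraic groups, arXiv:2212.03643.

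\bibitem{RW} S. Riche and G. Williamson, A simple character formula, arXiv:1904.08085.

\bibitem{So} P. Sobaje, On character formulas for simple and tilting modules, Adv. Math. 369
(2020), 107172.

\bibitem{Sra} S. Sra, On inequalities for normalized Schur functions, arXiv:1502.04753.

\bibitem{TZ1} D. M. Testerman and A. Zalesski, Spectra of non-regular elements in
irreducible representations of simple algebraic groups, arXiv:2106.05336.

\bibitem{TZ2} D. M. Testerman and A. Zalesski, Almost cyclic regular elements in irreducible
representations of simple algebraic groups, arXiv:2203.02900.

\bibitem{Wi} G. Williamson, Schubert calculus and torsion explosion, J. Amer. Math. Soc. 30
(2017), 1023--1046.

\bibitem{Za} A. Zalesski, Upper bounds for eigenvalue multiplicities of almost cyclic
elements in irreducible representations of simple algebraic groups, arXiv:2302.01824.

\end{thebibliography}

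\end{document}
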